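# The top rational cohomology of Sp₂g(ℤ)

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that $H^i_c(\mathcal A_g;\mathbb Q)=0$ for $i<2g$ and for $i=2g+1,\ 2g+3$, and we compute the groups in degrees $2g$ and $2g+2$. This answers questions of Brück–Patzt–Sroka and of Brown–Chan–Galatius–Payne. We also compute the first two cohomology groups of $\mathrm{SL}_n(\mathbb Z)$ below the Church–Farb–Putman vanishing range.

## 1. Introduction

Let $\mathcal A_g$ be the moduli space of principally polarized abelian varieties of dimension $g$. The group $H^i_c(\mathcal A_g;\mathbb Q)$ is dual to $H^{g^2+g-i}(\mathrm{Sp}_{2g}(\mathbb Z);\mathbb Q)$.

Brück, Patzt and Sroka [BPS, Question 1.1] asked whether $H^i_c(\mathcal A_g)=0$ for all $i<2g$. This is the symplectic analogue of the Church–Farb–Putman conjecture. Brown, Chan, Galatius and Payne [BCGP] asked whether $H_c^{2g+1}(\mathcal A_g)$ always vanishes.

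**Previous results.**

- For general $g$, vanishing was known for $i<g$ [BS], for $i=g$ [Gu, BSS], and for $i=g+1$ when $g\ge2$ [BPS].
- Hain [Ha] computed the cohomology for $g\le3$. The vanishing of $H_c^{2g+1}$ was known for $g\le4$ (see [BCGP]).
- Pal and Payne [PP], extending [BCGP], showed that $\dim H_c^{2g+k}(\mathcal A_g)$ grows at least exponentially for every $k\ge0$ other than $1$ and $3$.
- Brown, Panzer and Portner [BPP] embedded the enveloping algebra of the motivic Lie algebra in $\bigoplus_g W_0H_c^{2g}(\mathcal A_g;\mathbb R)$. This algebra is free on generators in genus $3,5,7,\dots$.
- Deng [De] proved the Church–Farb–Putman conjecture: $H^j(\mathrm{SL}_n(\mathbb Z);\mathbb Q)=0$ for $j>\binom{n-1}2$.

**New results.** Let $c_n$ be the number of compositions of $n$ into odd parts $\ge3$, with $c_0=1$. Put $b_g=c_0+\dots+c_g$ and $b_{-1}=0$. The $b_g$, $g\ge0$, are the Padovan numbers $1,1,1,2,2,3,4,5,7,9,\dots$.

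**Theorem A.** *For every $g\ge1$, the group $H^i_c(\mathcal A_g;\mathbb Q)$ vanishes if $i<2g$, $i=2g+1$ or $i=2g+3$. Moreover*
$$\dim H_c^{2g}(\mathcal A_g;\mathbb Q)=b_g,\qquad \dim H_c^{2g+2}(\mathcal A_g;\mathbb Q)=b_{g-2}.$$

Thus the highest nonzero rational cohomology of $\mathrm{Sp}_{2g}(\mathbb Z)$ is in degree $g^2-g$ and has dimension $b_g$. Combined with [PP], the theorem shows that $H_c^{2g+k}(\mathcal A_g)$ vanishes for all $g$ exactly when $k<0$ or $k\in\{1,3\}$.

**Theorem B.** *We have $\dim W_0H_c^{2g}(\mathcal A_g;\mathbb Q)=c_g$. For $n\ge3$,*
$$\dim H^{\binom{n-1}2}(\mathrm{SL}_n(\mathbb Z);\mathbb Q)=c_{n-1},\qquad \dim H^{\binom{n-1}2-1}(\mathrm{SL}_n(\mathbb Z);\mathbb Q)=c_n .$$

In particular, the embedding of [BPP] is an isomorphism.

**Method.** Rahm and Fuchs [RF] compute the homology of Bianchi groups by keeping the singular cusps in their complex. They then find a nonzero differential linking interior classes to the cusp stabilizers. We study a similar differential in Franke's filtration, whose graded pieces belong to the interior (the discrete spectrum) and to the cusps (Eisenstein series).

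Degree bounds on the graded pieces alone cannot prove Theorem A: for $g=6$ the discrete spectrum has a non-tautological class in degree $2g-2$. The main step, Proposition 5, shows that the differential from the interior to the Klingen cusp is onto unless a central $L$-value vanishes.

Deng's proof also combines Franke's theorem, regrouping by constant terms, and a weighted count based on [CL]. The summand with trivial cuspidal support has a topological model due to Franke [Fr08]; we compute what we need of it directly. We use Arthur's classification [Ar13] as a published theorem, and so inherit its reliance on the weighted fundamental lemma.

## 2. Background

### 2.1. Cohomology

Let $H$ be $\mathrm{GL}_n$ or $\mathrm{Sp}_{2h}$. Let $V$ be an irreducible finite-dimensional representation of $H(\mathbb R)$ whose infinitesimal character has integer coordinates. Ext groups are those of $(\mathfrak h,K)$-modules, with $K=\mathrm O(n)$ or $\mathrm U(h)$. Induction is normalized.

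Let $\mathbf A$ be the space of $K$-finite level one automorphic forms with the generalized infinitesimal character of $V$. For $\mathrm{GL}_n$ we allow polynomials in $\log|\det|$. Franke's comparison theorem [Fr98, Theorem 18] and Poincaré duality give
$$H^i_c(\mathcal A_g;\mathbb C)\cong\mathrm{Ext}^i(\mathbf A,\mathbb C),\qquad H^i_c(\mathcal P_n/\mathrm{GL}_n(\mathbb Z);{\det}^\varepsilon)\cong\mathrm{Ext}^i(\mathbf A,|\det|^{\frac{n-1}2}\mathrm{sgn}^\varepsilon).\tag{1}$$
Here $\mathcal P_n$ is the cone of positive definite forms.

Let $P$ be a standard parabolic with Levi factor $M$. Let $U$ be a module for $M$ whose generalized infinitesimal character, written $M$-dominantly, is obtained from that of $V$ by the Weyl element $\omega$. Shapiro's lemma and Kostant's theorem [BW, Chapter III] give
$$\mathrm{Ext}^i(\mathrm{Ind}_PU,V)\cong\mathrm{Ext}^{i-\ell(\omega)}(U,V_\omega).\tag{2}$$
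Here $V_\omega$ is $\delta_P^{1/2}$ times the $\omega$-summand of $H^*(\mathfrak n_P,V)$. The isomorphism is compatible with connecting maps.

### 2.2. Atoms

An **atom** is a representation $\tau=\sigma|\det|^c$, with $\sigma$ level one cuspidal on $\mathrm{PGL}_d$, whose infinitesimal character consists of $d$ distinct integers. We call these integers its **positions**.

By Clozel's purity lemma [Cl], the positions are symmetric about the **centre** $c\in\frac12\mathbb Z$. Join each position above $c$ to its mirror image by an **arc**. Then $\tau_\infty$ is induced from one essentially discrete series of $\mathrm{GL}_2(\mathbb R)$ for each arc, together with a character if $d$ is odd. Let $w$ be the length of the outer arc.

An atom is **bare** if $d=1$, and we then identify $|\cdot|^x$ with the integer $x$. Otherwise it is **heavy**. We apply the same two words to positions.

**Chenevier–Lannes** [CL, Theorem F]. *A heavy atom with $w\le22$ is of one of the following types:*

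- *$d=2$ and $w\in\{11,15,17,19,21\}$;*
- *$d=3$ and $w=22$;*
- *$d=4$, with arc lengths $(19,7)$, $(21,5)$, $(21,9)$ or $(21,13)$.*

For $d\ge2$ the completed $L$-function $\Lambda(s,\sigma)$ is entire. By [JS76] and the functional equation, its only possible zero in $\frac12\mathbb Z$ is $s=\frac12$. For $w=11$ and $w=15$ it has no zero there, because $\Delta$ and $E_4\Delta$ are positive on the imaginary axis.

### 2.3. The discrete spectrum

By [MW89], the twisted discrete representations of general linear groups are the **segments** $\sigma[a]|\det|^s$. Such a segment has centre $s$ and consists of the $a$ atoms $\sigma|\det|^{s+j}$, $j=-\frac{a-1}2,\dots,\frac{a-1}2$. Its only cuspidal constant term lists these atoms in increasing order.

For $\mathrm{Sp}_{2h}$ we use the following consequences of [Ar13] and [AMR]. They are explained in Taïbi's appendix to [HT].

**(A1)** The level one discrete spectrum in $\mathbf A$ is $\bigoplus_\psi\Pi_\psi$. Here $\psi=\sigma_0[a_0]\oplus\dots\oplus\sigma_t[a_t]$ is a sum of self-dual segments of centre $0$ and total dimension $2h+1$. It gives the Satake parameters and the infinitesimal character of $\Pi_\psi$. The first summand has odd dimension, and the others have dimension divisible by $4$.

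**(A2)** The positions of $\psi$ form a **middle interval** $[-m,m]$, where $2m+1=a_0$, and pairs of opposite intervals. There is one pair, of length $a_i$, for each arc of $\sigma_i$. List these lengths as $n_1,n_2,\dots$ and put $e=\sum n_j$. Then $\Pi_\psi$ is a finite sum of modules $A_{\mathfrak q}(\lambda)$ with Levi factors $\mathrm{Sp}_{2m}(\mathbb R)\times\prod \mathrm U(p_j,q_j)$, where $p_j+q_j=n_j$.

**(A3)** $\dim\mathrm{Ext}^*(\Pi_\psi,V)=2^{h-t}$.

By [VZ], $\mathrm{Ext}^*(A_{\mathfrak q}(\lambda),V)$ is the cohomology of the compact dual of the Levi factor, shifted by $\binom{e+1}2+em-\sum p_jq_j$. This shift is at least
$$R(\psi):=\tbinom{e+1}2+em-\sum_j\lfloor n_j^2/4\rfloor.\tag{3}$$

### 2.4. Franke's filtration

Hecke eigenvalues and [JS81] give a decomposition $\mathbf A=\bigoplus_\Sigma\mathbf A_\Sigma$ over **supports** $\Sigma$. A support is a set of atoms whose positions partition the infinitesimal character. For $\mathrm{Sp}_{2h}$ we view the infinitesimal character as a symmetric set of $2h+1$ integers, and $\Sigma$ is stable under duality.

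For $\mathrm{GL}_n$, a **datum** $D$ is a partition of $\Sigma$ into segments $B_1,\dots,B_l$. For $\mathrm{Sp}_{2h}$ it is a decomposition
$$\Sigma=B_1\sqcup\dots\sqcup B_l\sqcup\psi\sqcup B_l^\vee\sqcup\dots\sqcup B_1^\vee,$$
where the $B_i$ are segments of positive centre. We call the $B_i$ **blocks** and their atoms **outer**. Blocks are listed by decreasing centre, with ties broken by a fixed total order on segments.

A datum determines a parabolic $P_D$, with Levi factor $M_D$, and a module
$$I_D=\mathrm{Ind}_{P_D}\big(B_1[\log]\otimes\dots\otimes B_l[\log]\otimes\Pi_\psi\big),\qquad B[\log]=B\otimes\mathbb C[\log|\det|].$$
For $\mathrm{GL}_n$, omit $\psi$ here and below.

Let $\mathrm{ct}_Df$ be the component of the constant term of $f$ along $P_D$ that has the generalized $M_D$-infinitesimal character of $D$. Let $\mathcal E_D$ be the span of the Laurent coefficients, along generic lines, of all derivatives of the Eisenstein series at $D$.

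We use the constant term formula for Eisenstein series [MW95, II.1.7], [BL, §6]. Since the infinitesimal character is regular, at most one double coset in that formula contributes to any given $\mathrm{ct}_{D'}$. In particular $\mathrm{ct}_D\mathcal E_D=I_D$.

Regularity also excludes blocks of centre $0$ for $\mathrm{Sp}_{2h}$, and makes the automorphism groups in Franke's groupoids trivial. So [Fr98, Theorem 14] gives:

**(F)** *There are linear maps $E_D:I_D\to\mathcal E_D$ with $\mathrm{ct}_DE_D=\mathrm{id}$ and $\mathbf A_\Sigma=\sum_DE_D(I_D)$.*

## 3. Refining the filtration

A sequence of atoms $(\tau_1,\dots,\tau_j)$ is a **word** of $f$ if $\tau_1\otimes\dots\otimes\tau_j$ occurs on the general linear factors of a cuspidal constant term of $f$. For $\mathrm{Sp}_{2h}$, regularity implies that the letters of a word and their duals have disjoint positions. So no letter has centre $0$.

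**Lemma 1.** *Every letter of every word of $f\in\Pi_\psi$ has negative centre.*

*Proof.* The first letter has negative centre by Langlands' square-integrability criterion [MW95, I.4.11]. Suppose that $\tau$ is the first letter of positive centre, and let $\tau'$ precede it.

The pair $\{\tau',\tau\}$ is not a segment. Otherwise its centres would be $\mp\frac12$, and the positions of $\tau'$ would be the negatives of those of $\tau$. So this support has only one datum. By (F), every nonzero automorphic form with this support has the word $(\tau,\tau')$.

Apply this to the constant term of $f$ along the parabolic in which these two factors are merged. It shows that exchanging $\tau'$ and $\tau$ gives another word of $f$. Repeating the exchange brings $\tau$ to the front, a contradiction. ∎

A **link** is a pair $\{\tau,\tau|\det|\}\subset\Sigma$. It is **joined** in $D$ if it lies in one block, or if it is a pair of bare atoms $\{x,x+1\}$ in $\psi$ with $x\ge0$.

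For $\mathrm{Sp}_{2h}$, let $T(D)$ be the sum of $dc$ over the heavy outer atoms. For $\mathrm{GL}_n$ put $T=0$. Write $D'\le D$ if either

- $T(D')<T(D)$, or
- $D'$ and $D$ have the same heavy outer atoms, and every link joined in $D$ is joined in $D'$.

This is a partial order.

**Lemma 2.** *If $\mathrm{ct}_{D'}\mathcal E_D\ne0$, then $D'\le D$.*

*Proof.* Some $f\in\mathcal E_D$ has a word whose initial part $J$ lists the outer atoms of $D'$, block by block. By the constant term formula, $J$ is a shuffle of:

- the $p_i$ lowest atoms of each block $B_i$ of $D$, in increasing order;
- the duals of the $p_i'$ highest atoms of $B_i$, where $p_i+p_i'\le|B_i|$;
- an initial part of a word of $\Pi_\psi$.

Only the first kind occurs for $\mathrm{GL}_n$.

For $\mathrm{Sp}_{2h}$, a heavy block $B_i$ of centre $s_i>0$, with atoms of rank $d$, contributes at most $d(p_i-p_i')s_i\le d|B_i|s_i$ to $T(D')$. Heavy letters of the third kind contribute negatively by Lemma 1. Hence $T(D')\le T(D)$, and equality forces the heavy outer atoms to agree.

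Assume that they agree, and consider a link joined in $D$. If its upper atom is not in $J$, that atom is bare and lies in the middle interval of $D'$. The link is then joined in $D'$.

If its upper atom is in $J$, then by Lemma 1 the link lies in some $B_i$. So the lower atom precedes the upper one in $J$. The blocks of $D'$ are listed by decreasing centre, so both atoms lie in the same block of $D'$. ∎

Let $\mathcal D$ be a downward closed set of data. Then
$$\sum_{D\in\mathcal D}\mathcal E_D=\{f\in\mathbf A_\Sigma:\ \mathrm{ct}_{D'}f=0\text{ for all }D'\notin\mathcal D\}.$$
Lemma 2 gives one inclusion. For the other, write $f=\sum E_D\varphi_D$; if $D$ is maximal with $\varphi_D\ne0$, then $\mathrm{ct}_Df=\varphi_D$. Consequently every interval in the order defines a subquotient of $\mathbf A_\Sigma$, filtered by the corresponding modules $I_D$.

A **bare link** is a link $\{x,x+1\}$ of bare atoms, with $x\ge0$ in the symplectic case. It is **bad** if $x+\frac12$ is the centre of an atom $\sigma|\det|^c\in\Sigma$ with $L(\frac12,\sigma)=0$. Otherwise it is **good**.

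Let $F$ be a set of good bare links joined in $D$. The data obtained from $D$ by cutting subsets of $F$ form an interval, which we call a **cube**. Write $\mathbf A(D,F)$ for its subquotient.

On each factor of $M_D$, the links of $F$ in $B_i$ or $\psi$ define a downward closed cube. Write $N(B_i,F)$ and $N(\psi,F)$ for the resulting modules of automorphic forms. For a heavy block, $N(B,F)=B[\log]$.

**Proposition 3.** *The map $\mathrm{ct}_D$ induces a filtered isomorphism*
$$\mathbf A(D,F)\cong\mathrm{Ind}_{P_D}\Big(\bigotimes_iN(B_i,F)\otimes N(\psi,F)\Big).$$

*Proof.* The map is defined on the subquotient by Lemma 2. Let $D'$ lie in the cube. Let $\omega$ rearrange its blocks so that the pieces of $B_1$ come first, then those of $B_2$, and so on, ending with the pieces cut from $\psi$. The order within each group is kept.

The only term of the constant term formula that contributes to $\mathrm{ct}_DE(\varphi,\lambda)$ is
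$$E^{M_D}(M(\omega,\lambda)\varphi,\omega\lambda).$$
So $\mathrm{ct}_D$ maps into the stated module and respects the filtrations. On $I_{D'}$ it acts through the Taylor series of $M(\omega,\lambda)$. It suffices to show that this operator is holomorphic and invertible at $D'$.

The operator is a product of exchanges of two blocks. Each exchange involves a heavy block $B$, built from some $\sigma$, and a proper piece $Y=[x,y]$ of a bare block or bare middle interval $\widehat Y$ of $D$. Suppose that $Y$ precedes $B$ in $D'$; the other case is the mirror image. The centres then satisfy
$$c(Y)\ge c(B)\ge c(\widehat Y).$$

This has two consequences. First, $Y$ is not the bottom piece of $\widehat Y$, so the link $\{x-1,x\}$ belongs to $F$ and is good. Second, $c(B)$ lies in the convex hull of $\widehat Y$. The positions of $B$ form intervals placed symmetrically about $c(B)$ and disjoint from $\widehat Y$. So $\sigma$ has even rank and every arc of $B$ passes over $\widehat Y$.

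Up to a nonzero constant, the exchange is the normalized archimedean operator times
$$\prod_c\frac{\Lambda(z+x-c,\sigma^\vee)}{\Lambda(z+y+1-c,\sigma^\vee)},$$
near $z=0$. Here $c$ runs over the centres of the atoms of $B$.

A zero or pole at $z=0$ requires $L(\frac12,\sigma)=0$ and a centre equal to $x-\frac12$ or $y+\frac12$. If $y+\frac12$ is a centre, then so is $x-\frac12$, because $c(B)\le c(Y)$. In either case $\{x-1,x\}$ would be bad. So the scalar is holomorphic and nonzero.

Embed $Y_\infty$ and $B_\infty$ in representations induced from characters and discrete series. The archimedean operator becomes a product of normalized operators for representations $|\cdot|^{x'}\times\delta$ of $\mathrm{GL}_3(\mathbb R)$, with $x'$ strictly under the arc $\delta$. These representations are irreducible by Speh's criterion [Mo]. The normalized operator in the dominant direction is holomorphic and nonzero [Ar89, Theorem 2.1], hence invertible. Its inverse is the operator in the other direction. ∎

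## 4. The differential into the cusp

### 4.1. Compact duals

Let $\mathcal L_m=H^*(\mathfrak{sp}_{2m},\mathrm U(m))$ be the cohomology of the Lagrangian Grassmannian. Its Poincaré polynomial is $\mathcal L_m(q)=\prod_{i=1}^m(1+q^{2i})$. It is generated by Chern classes, so restriction $\mathcal L_m\to\mathcal L_{m-1}$ is onto.

Let $\Omega_a^\varepsilon=H^*(\mathfrak{sl}_a,\mathrm O(a);\mathrm{sgn}^\varepsilon)$. Then $\Omega_a^0$ is the exterior algebra on the Borel classes $x_{4j+1}$ with $3\le2j+1\le a$. For odd $a$, $\Omega_a^1=0$. For even $a$, $\Omega_a^1$ is $\Omega^0_a$ times the Euler class, which has degree $a$.

Put $t=1+\varepsilon$. For $a>t$, restriction $\Omega_a^\varepsilon\to\Omega_t^\varepsilon\otimes\Omega_{a-t}^\varepsilon$ is onto. Its kernel $U_a^\varepsilon$ has Poincaré polynomial
$$U_a^0(q)=q^{2a-1}\Omega^0_{a-1}(q)\quad(a\text{ odd}),\qquad U_a^1(q)=q^{3a-3}\Omega^0_{a-2}(q)\quad(a\text{ even}),\tag{4}$$
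and is zero for the other parity of $a$.

For a bare segment $B$ of length $a$, and the character $V$ of sign $\varepsilon$, the space $\mathrm{Ext}^*(B[\log],V)$ is $\Omega_a^\varepsilon$ shifted up by one. We denote this shift by a bar.

### 4.2. Cutting one link

Cutting one link in a discrete datum gives an extension
$$0\to\Pi\to N\to I[\log]\to0,$$
where $I$ is induced from a maximal parabolic. For $\mathrm{GL}_n$ we work modulo the centre in this subsection. By (2),
$$\mathrm{Ext}^*(I,V)=X\oplus\xi X,\qquad\mathrm{Ext}^*(I[\log],V)=\xi X,$$
where $\xi$ is the degree one class of the split centre of the Levi factor.

**Lemma 4.** *The Eisenstein series of $I$ has at most a simple pole, with residue $\rho:I\to\Pi$. The connecting map $\partial:\mathrm{Ext}^i(\Pi,V)\to\mathrm{Ext}^{i+1}(I[\log],V)$ is $\pm\xi\wedge\rho^*$.*

*Proof.* The polar coefficients map to zero in $I[\log]$, so they lie in $\Pi$, where the Casimir operator is scalar. The Casimir eigenvalue of the Eisenstein series has nonzero derivative at the point in question. This excludes a pole of order at least two.

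Write the series as $z^{-1}\rho+E_0+\cdots$, and let $I[z]/z^2$ be the first order deformation of $I$. The map $f_0+zf_1\mapsto E_0f_0+\rho f_1$ from $I[z]/z^2$ to $N$ is equivariant. It induces $\rho$ on submodules and the inclusion $I\subset I[\log]$ on quotients. By (2), the connecting map of $I[z]/z^2$ is $\pm\xi\wedge$. ∎

For a bare segment, $I$ is the space of densities on a Grassmannian. The pole is at the edge of convergence, and $\rho$ is a nonzero multiple of integration. Hence $\partial$ is a nonzero multiple of the restriction map on compact duals.

For the symplectic case, fix $\psi'$ and put $\psi_m=\psi'\oplus1[2m+1]$. Let $Q_m=\mathrm{Ext}^*(\Pi_{\psi_m},V)$, with the appropriate $V$. By (A1), $e=\frac12\dim\psi'$ is even.

**Proposition 5.** *Let $m\ge1$, and suppose that $\{m-1,m\}$ is good for the support $\psi_m$. Then the map $\partial:Q_m^i\to Q_{m-1}^{i-e}$ obtained by cutting this link is onto. Its kernel lies in degrees at least $R(\psi_m)+2m$. If $\psi'$ is empty, the kernel has Poincaré polynomial $q^{2m}\mathcal L_{m-1}(q)$.*

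*Proof.* In (2) we have $\ell(\omega)=e$, and $\mathrm{GL}_1$ acts on $V_\omega$ by $|\cdot|^m\mathrm{sgn}^e=|\cdot|^m$. So $X$ is $Q_{m-1}$ shifted by $e$.

*Step 1: the model case.* Let $I_m=|\cdot|^m\rtimes1$ be the module of densities on $\mathbb{RP}^{2m-1}$, and let $Z$ be the kernel of integration $I_m\to\mathbb C$. The map
$$\mathrm{Ext}^*(\mathbb C,\mathbb C)=\mathcal L_m\longrightarrow\mathrm{Ext}^{\rm even}(I_m,\mathbb C)=\mathcal L_{m-1}$$
is restriction, so it is onto. The long exact sequence gives $\mathrm{Ext}^{\rm even}(Z,\mathbb C)=0$.

The module $Z$ is semisimple. For $m=1$ it is a sum of two discrete series. For $m\ge2$ its dual is the space of even functions on $S^{2m-1}$ modulo constants. The $K$-types are the spherical harmonics of bidegree $(a,b)$, with $a+b$ even and positive, each occurring once. Differentiation by $z_i\partial_{\bar z_j}+z_j\partial_{\bar z_i}$ sends $(a,b)$ to $(a+2,b)$, $(a+1,b-1)$ and $(a,b-2)$. The coefficients are nonzero multiples of $a+b$, $m$ and $a+b+2m-2$. These transitions and their conjugates show that $Z$ is irreducible.

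*Step 2: composition factors.* Let $\pi'$ be an irreducible summand of $\Pi_{\psi_{m-1}}$. It is cohomologically induced from a character of $\mathrm{Sp}_{2m-2}(\mathbb R)\times U$, where $U=\prod\mathrm U(p_j,q_j)$. Let $\mathcal R$ be cohomological induction from $\mathrm{Sp}_{2m}(\mathbb R)\times U$, using the character of $U$ that gives the same positions. These positions exceed $m$, so we are in the good range.

The functor $\mathcal R$ is exact and preserves irreducibility. For irreducible $Z'$ with the infinitesimal character of $\mathbb C$,
$$\mathrm{Ext}^{*+R}(\mathcal RZ',V)\cong\mathrm{Ext}^*(Z',\mathbb C)\otimes H_U .$$
Here $R\ge R(\psi_m)$ is the shift from §2.3, and $H_U$ is the evenly graded cohomology of the compact dual of $U$ [KV, VZ].

Both parabolic induction and $\mathcal R$ take standard characters to standard characters. Comparing their parameters gives the change of polarization formula in the Grothendieck group (see [Ma] and [MR, §10]):
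$$\big[\,|\cdot|^m\rtimes\pi'\,\big]=\big[\mathcal R(\mathrm{sgn}^e|\cdot|^m\rtimes1)\big]=[\mathcal RI_m].$$
So $|\cdot|^m\rtimes\pi'$ has the factor $\pi=\mathcal R\mathbb C$ once. By Step 1, its other composition factors have Ext groups only in degrees $\not\equiv R\pmod2$.

*Step 3: the archimedean operator.* By [VZ, Theorem 6.16], the standard module of $\pi'$ is induced from:

- the characters $|\cdot|^x$ with $1\le x<m$;
- essentially discrete series of $\mathrm{GL}_2(\mathbb R)$ with positions $(y,-y')$, where $y,y'>m$;
- a discrete series of a symplectic group.

The standard module of $\pi$ has the one additional factor $|\cdot|^m$. As in Proposition 3, this factor commutes with the $\mathrm{GL}_2$ factors through invertible operators. Their normalizing factors involve only $\Gamma_{\mathbb C}$ at positive arguments. Hence $\pi$ is the unique irreducible quotient of $|\cdot|^m\rtimes\pi'$.

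The other rank one factors of the intertwining operator $M_\infty(s)$ on $|\cdot|^s\rtimes\pi'$ converge at $s=m$. So $M_\infty(s)$ is holomorphic there. It is nonzero, being a factor of the long intertwining operator of the standard module.

*Step 4: the residue.* By the Gindikin–Karpelevich formula, the global operator is $M_\infty(s)$ times
$$\frac{\zeta(s-m+1)}{\zeta(s+m)}\prod_{\sigma[a]\subset\psi'}\frac{L(s-\frac{a-1}2,\sigma)}{L(s+\frac{a+1}2,\sigma)} .$$
The denominators are finite and nonzero at $s=m$. Since the link is good, $\Lambda(m-\frac{a-1}2,\sigma)\neq0$. Its gamma factors have positive arguments, so $L(m-\frac{a-1}2,\sigma)\ne0$ as well. The scalar therefore has a simple pole at $s=m$.

The module $\Pi_{\psi_m}$ is semisimple, so $\rho$ factors through $\bigoplus_{\pi'}\pi$. The constant term of $\rho$ contains a nonzero multiple of $\bigoplus M_\infty(m)$. Hence $\bigoplus\pi\to\Pi_{\psi_m}$ is injective.

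Both sides have total Ext dimension $2\dim Q_{m-1}$, by Step 2 and (A3). Every summand of $\Pi_{\psi_m}$ has nonzero Ext. So the map is an isomorphism.

*Step 5: parity.* We may now treat each $\pi'$ separately. The corresponding part of $X$ lies in degrees $\equiv R\pmod 2$. By Step 2, the kernel of $|\cdot|^m\rtimes\pi'\to\pi$ has no Ext in those degrees. So $\rho^*$ maps onto this part of $X$. Its kernel has Poincaré polynomial
$$q^RH_U(q)\big(\mathcal L_m(q)-\mathcal L_{m-1}(q)\big)=q^{R+2m}H_U(q)\mathcal L_{m-1}(q).$$
Lemma 4 completes the proof. ∎

### 4.3. Cutting many links

Write $P\preceq P'$ if $P'-P$ is $1+q$ times a polynomial with nonnegative coefficients. Put $p_0=P_0=1$ and $p_1=q$, and define
$$p_n=\sum_aq^{2a}\Omega^0_{a-1}(q)\,p_{n-a}\quad(n\ge2),\qquad P_m=q^{2m}\mathcal L_{m-1}(q)+\sum_aq^{2a}\Omega^0_{a-1}(q)\,P_{m-a}\quad(m\ge1).$$
The sums run over odd $a\ge3$, at most $n$ or $m$ respectively.

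**Proposition 6.**

(a) *Let $B$ be a bare segment of length $n$, let $V$ have sign $\varepsilon$, and let $F$ omit $j$ of the links of $B$. Then $\mathrm{Ext}^i(N(B,F),V)=0$ for $i<2n-1-2j$. If $j=0$ and $\varepsilon=0$, the Poincaré polynomial is $\preceq p_n$. If $j=0$, $\varepsilon=1$ and $n\ge3$, the groups vanish for $i\le2n$.*

(b) *Let $F$ omit $j$ of the $m$ bare links of $\psi_m$, including all the bad ones. Then $\mathrm{Ext}^i(N(\psi_m,F),V)=0$ for $i<R(\psi_m)+2m-2j$. If $\psi'$ is empty and $j=0$, the Poincaré polynomial is $\preceq P_m$.*

*Proof.* (a) First let $j=0$, and filter by the number of cut links. The first page of the spectral sequence is
$$C(n)=\bigoplus_{a_1+\dots+a_l=n}\overline\Omega{}^\varepsilon_{a_1}\otimes\dots\otimes\overline\Omega{}^\varepsilon_{a_l}.$$
By Proposition 3, the components of $d_1$ are $\pm1\otimes\partial\otimes1$.

For $n>t$, the terms with $a_1=t$ form a subcomplex. By §4.1, the component of $d_1$ from the remaining terms to this subcomplex is onto. So $C(n)$ has the same cohomology as the kernel of that component. Filtering the kernel by $a_1$ gives the graded pieces $\overline U{}^\varepsilon_a\otimes C(n-a)$.

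By (4), $\overline U{}^\varepsilon_a$ lies in degrees at least $2a+2\varepsilon$. The complex $C(t)$ is one-dimensional, in degree $2t-1$. All the assertions for $j=0$ follow by induction.

For $j>0$, let $F'$ be $F$ together with one omitted link. Proposition 3 gives
$$0\to N(B,F)\to N(B,F')\to\mathrm{Ind}\big(N(B',F)\otimes N(B'',F)\big)\to0,\tag{5}$$
where $B'$ and $B''$ are the two sides of that link. By induction, the middle term has no Ext below degree $2n+1-2j$, and the last has none below degree $2n-2j$. The bound follows.

(b) All summands of $\psi'$ have centre $0$. So the links that are bad for $\psi_m$ are exactly the first $m_0$, for some $m_0\le m$. Suppose first that $F$ omits only these. The first page is
$$C(m)=\bigoplus\overline\Omega{}^0_{a_1}\otimes\dots\otimes\overline\Omega{}^0_{a_l}\otimes Q_{m'},\qquad m'=m-\sum a_i\ge m_0,$$
with each term shifted by $e(m-m')=R(\psi_m)-R(\psi_{m'})$. The signs are trivial because $e$ is even.

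For $m>m_0$, argue as in (a), using Proposition 5 for the term $Q_m$. The graded pieces are the kernel in Proposition 5 and the complexes $\overline U{}^0_a\otimes C(m-a)$, shifted by $ea$. Induction from $C(m_0)=Q_{m_0}$ gives vanishing below $R(\psi_m)+2(m-m_0)$. It also gives the bound $P_m$ when $\psi'$ is empty.

Any further omitted link is good for $\psi_m$, so the analogue of (5) applies. By (a) and induction, its last term has no Ext below degree $R(\psi_m)+2m+1-2j$. The bound follows. ∎

## 5. Supports with a heavy atom

**Proposition 7.** *Suppose that $\Sigma$ contains a heavy atom, and take $V$ as in (1). For $\mathrm{Sp}_{2g}$ we have $\mathrm{Ext}^i(\mathbf A_\Sigma,V)=0$ when $i\le2g+3$. For $\mathrm{GL}_n$ this holds when $i\le2n$.*

We treat $\mathrm{Sp}_{2g}$ first. The positions of $\Sigma$ are all the integers in $[-g,g]$.

### 5.1. Reduction to a cube

Let $F$ be the set of all good bare links. The data are partitioned into cubes $(D,F)$. Order these by increasing $T(D)$, and then by decreasing number of joined links. Initial unions are downward closed, so $\mathbf A_\Sigma$ is filtered by the modules $\mathbf A(D,F)$. Fix one of them, and suppose that its $\mathrm{Ext}^i$ is nonzero.

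A **run** is a maximal interval of bare positions. We use the following counts:

- $k$, the number of heavy blocks of $D$;
- $N$, the number of heavy positions $\ge0$;
- $\nu$, the number of runs contained in $[1,g]$;
- $u$, the number of those runs that lie under no arc;
- $J$, the number of bad links;
- $\beta$, the number of pairs consisting of an arc and a positive bare position under it.

Each of the $\nu$ runs lies directly above a heavy position $\ge0$. If the run lies under no arc, that position is the top of a heavy block or of $\psi$. Indeed, every bare position in the convex hull of a heavy segment lies under an arc; and a nonnegative top of $B_i^\vee$ lies strictly inside the hull of $B_i$. Hence
$$\nu\le N,\qquad u\le k+1,\qquad\beta\ge\nu-u.\tag{6}$$

Call a position **fixed** if it is not an end of an arc. For a set $S$ of atoms, define
$$\kappa(S)=\#\{\text{arcs}\}+\#\{\text{crossing pairs of arcs}\}+2\,\#\{\text{nested pairs of arcs}\}+\#\{(\text{arc},\ \text{fixed position under it})\}.$$
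A single atom has $\kappa=\lfloor d^2/4\rfloor$.

Let $B$ be a segment of $a$ atoms of rank $d=2r+\delta$, with $\delta\in\{0,1\}$. Then $B_\infty$ is cohomologically induced from a character of $\mathrm{GL}_a(\mathbb C)^r\times\mathrm{GL}_a(\mathbb R)^\delta$. By [VZ], its cohomology vanishes below degree
$$r^2a^2-r\tbinom a2+\delta ra^2=\kappa(B).$$

The number of bare blocks of $D$ is $\nu$ plus the number of cut bad links. So (2), the Künneth formula, and Propositions 3 and 6 give
$$i\ge\ell(\omega)+\sum_j\kappa(B_j)+R(\psi)+k+2\,\#\{\text{positive bare positions}\}-\nu-2J.\tag{7}$$

### 5.2. Counting inversions

List the positions of $B_1,\dots,B_l,\psi,B_l^\vee,\dots,B_1^\vee$, each group in decreasing order. This list has $2\ell(\omega)+n_-$ inversions, where $n_-$ is the number of negative positions in the blocks.

Between different groups, a crossing pair of arcs gives at least one inversion. A nested pair gives two, and a fixed position under an arc gives one. Thus
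$$2\ell(\omega)+n_-\ge\kappa(\Sigma)-2\sum_j\kappa(B_j)-\kappa(\psi).$$

In the notation of (A2), $\kappa(\psi)=e^2+e+2em-\sum\binom{n_j}2$. So (3) reads $2R(\psi)=\kappa(\psi)-\sum\lfloor n_j/2\rfloor$. The number of arcs that pass over $0$ and are not centred at $0$ is $z=2n_-+2\sum\lfloor n_j/2\rfloor$. Therefore
$$2\Big(\ell(\omega)+\sum_j\kappa(B_j)+R(\psi)\Big)\ge\kappa(\Sigma)-z/2.\tag{8}$$

For a heavy atom $\tau$, let $\phi(\tau)$ count the pairs consisting of an arc of $\tau$ and a position of another atom under that arc. Then
$$\kappa(\Sigma)-z/2\ \ge\sum_{\tau\text{ heavy}}\Big(\lfloor d^2/4\rfloor+\tfrac12\phi(\tau)\Big)+\beta.\tag{9}$$
To check this, note that a crossing or nested pair of arcs from different atoms contributes $1$ on the right. A fixed position under an arc of another atom contributes $\frac12$ through $\phi$. The remaining $\frac12$ accounts for $\beta$ when the position is bare and nonzero, and for $z/2$ when the position is $0$.

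Put $\theta(\tau)=1$ if $L(\frac12,\sigma)=0$ and the centre of $\tau$ lies between two adjacent bare positions. Otherwise put $\theta(\tau)=0$. Then $2J\le\sum\theta(\tau)$. Let $\eta=1$ if $0$ is heavy and $\eta=0$ otherwise. Define
$$y(\tau)=\lfloor d^2/4\rfloor+\tfrac12\phi(\tau)-3d-2\theta(\tau),\qquad Y=\tfrac12\Big(\eta+\sum_{\tau\text{ heavy}}y(\tau)\Big).$$

There are $\frac12(\sum d-\eta)$ positive heavy positions, and $N=\frac12(\sum d+\eta)$. Combining (7), (8) and (9) gives
$$i-2g\ \ge\ Y+k+N-\nu+\beta/2.$$
By (6), this yields two bounds:
$$i-2g\ge Y+\frac\beta2,\qquad i-2g\ge Y+\frac{N-1}2.\tag{10}$$

### 5.3. The contribution of an atom

**Lemma 8.** *Every heavy atom has $y\ge0$. If $11<w\le22$ then $y\ge1$, and if $w=22$ then $y\ge3$. If some heavy atom has centre $0$, then $Y\ge\frac12$.*

*Proof.* The outer arc contributes $w+1-d$ to $\phi$. Let $\phi'$ be the contribution of the inner arcs.

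For odd $d$, the number $w$ is even and $\theta=0$. So
$$y=\tfrac14(d-7)^2+\tfrac12(w-24)+\tfrac12\phi'.$$
Either $w\ge24$ and $y\ge0$, or $(d,w)=(3,22)$ and $y\ge3$.

For even $d$,
$$y=\tfrac14(d-6)(d-8)+\tfrac12(w-23)+\tfrac12\phi'-2\theta.$$
By §2.2, the cases are as follows.

| Case | Input | Bound |
|---|---|---|
| $d=2$, $w=11$ | $\theta=0$ | $y=0$ |
| $d=2$, $w=15$ | $\theta=0$ | $y=2$ |
| $d=2$, $w\ge17$ | $\theta\le1$ | $y\ge1$ |
| $d=4$, $w=19$ | $\phi'=6$ | $y\ge1$ |
| $d=4$, $w=21$ | $\phi'\ge4$ | $y\ge1$ |
| $d=4$, $w\ge23$ | $\theta\le1$ | $y\ge0$ |
| $d\ge6$, $w\ge23$ | $\phi'\ge4\theta$ | $y\ge0$ |

In the last row, $\theta=1$ puts two bare positions under each inner arc.

Finally, let $\tau$ have centre $0$. If $d$ is odd, then $\eta=1$. If $d$ is even, then $w$ is even, so $w\ge24$. Also $\theta=0$, and $0$ lies under every arc, so $y\ge1$. ∎

### 5.4. Proof of Proposition 7

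Suppose that $i\le2g+3$. By (10),
$$\beta\le6-2Y,\qquad N\le7-2Y.$$

Suppose that a heavy atom has centre $0$. Its hull contains $w/2$ positive positions, each of which is heavy or is counted by $\beta$. So
$$w/2\le N+\beta\le13-4Y\le11.$$
As $w$ is even, this forces $w=22$. But then $Y\ge\frac32$ by Lemma 8, which contradicts the same inequality.

So the heavy atoms come in dual pairs $\tau\ne\tau^\vee$, and $Y\ge y(\tau)$ for each of them. The hull of $\tau$ contains at least $w$ nonzero positions. At most $2N$ of them are heavy. At most $\beta$ are bare, since a negative position under $\tau$ reflects to a positive position under $\tau^\vee$. Hence
$$w\le2N+\beta\le20-6y(\tau).$$
By Lemma 8 and §2.2, this forces $w=11$.

Let there be $p$ dual pairs. Then $N=2p$, so $1\le p\le3$. All $2p$ arcs have length $11$, so no two are nested. Each arc has ten positions under it, of which at most $2p-1$ are heavy and at most one is $0$. Thus $\beta\ge p(10-2p)\ge8$. This contradicts $\beta\le6$ and proves the symplectic case.

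For $\mathrm{GL}_n$, let $N,\nu,u,\beta$ count over all positions. Then $\nu\le N+1$, $u\le k+1$, $\beta\ge\nu-u$ and $J\le\sum\theta$. Counting inversions gives $\ell(\omega)+\sum\kappa(B_j)\ge\kappa(\Sigma)$. Inequality (9) holds with $z=0$ and with $\beta/2$ in place of $\beta$. The same calculation gives
$$i-2n\ \ge\ \sum_\tau y(\tau)+k+N-\nu+\frac\beta2\ \ge\ \frac{N+k-2}2.$$
This is positive because $N\ge2$ and $k\ge1$. ∎

## 6. Proofs of the theorems

**Proof of Theorem A.** By (1) and Proposition 7, only the support consisting of bare atoms contributes in degrees at most $2g+3$. For that support, $\mathbf A_\Sigma=N(1[2g+1],F)$, where $F$ contains every bare link. By Proposition 6(b), its Poincaré polynomial is $\preceq P_g$.

We have $\Omega^0_a(q)=1+O(q^5)$. Also $\mathcal L_0(q)=1$, and $\mathcal L_m(q)=1+q^2+O(q^4)$ for $m\ge1$. The recursion therefore gives
$$P_g=q^{2g}\big(b_g+b_{g-2}\,q^2+O(q^4)\big).$$
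This proves the vanishing statements. The coefficients in degrees $2g-1$, $2g+1$ and $2g+3$ are zero. So subtracting a nonnegative multiple of $1+q$ cannot change those in degrees $2g$ and $2g+2$. ∎

**Proof of Theorem B.** Put $h_n^i=\dim H_c^i(\mathcal P_n/\mathrm{GL}_n(\mathbb Z);\mathbb Q)$. For $n\ge1$ the recursion gives
$$p_n=c_{n-1}q^{2n-1}+c_nq^{2n}+O(q^{2n+4}).$$
By Propositions 6(a) and 7, there is an integer $\delta_n\ge0$ with
$$h_n^{2n-1}=c_{n-1}-\delta_n,\qquad h_n^{2n}=c_n-\delta_n.$$

The isomorphism in [BCGP, §1.3] states that
$$h_n^i=\dim W_0H_c^i(\mathcal A_n)+\dim W_0H_c^{i-1}(\mathcal A_{n-1}).$$
By Theorem A, both $h_n^{2n}$ and $h_{n+1}^{2n+1}$ therefore equal $\dim W_0H_c^{2n}(\mathcal A_n)$. Hence $\delta_{n+1}=\delta_n$. Since $c_1=0$, we have $\delta_1=0$, and so every $\delta_n$ is zero. This proves the first assertion.

Finally, $H^{\binom{n+1}2-i}(\mathrm{SL}_n(\mathbb Z);\mathbb Q)$ is dual to
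$$\bigoplus_{\varepsilon=0,1}H_c^i(\mathcal P_n/\mathrm{GL}_n(\mathbb Z);{\det}^\varepsilon).$$
For $n\ge3$ and $i\le2n$, the summand with $\varepsilon=1$ vanishes by Propositions 6(a) and 7. Taking $i=2n-1$ and $i=2n$ gives the remaining assertions. ∎
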